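\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cK{\mathcal K}\def\cF{\mathcal F}\def\cC{\mathcal C}\def\cG{\mathcal G}
\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}
\def\sT{{\mathsf T}}\def\op{{\mathsf{op}}}\def\nuc{{\mathsf{nuc}}}
\def\normal{{\mathsf N}}\def\mmse{{\mathsf{mmse}}}\def\amp{{\mathsf{amp}}}
\def\Ramp{{\mathsf R}_{\mathsf{amp}}}\def\Err{{\mathsf{Err}}}
\def\size{{\mathsf{size}}}\def\lift{{\mathsf{lift}}}
\def\Tr{\operatorname{Tr}}\def\Var{\operatorname{Var}}

\title{The Exact Barrier to High-Dimensional Regression\\ with Convex Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

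\begin{document}
\maketitle

\begin{abstract}
We study the estimation of $\beta_0\in\R^p$ from $n\asymp p$ Gaussian linear measurements, when the distribution of its coordinates is known. Celentano and Montanari showed that, under mild conditions, least squares with a convex penalty is never better, and is often worse, than Bayes approximate message passing (Bayes-AMP). Their bound does not cover convex programs in additional variables, such as the sum-of-squares hierarchy.

We determine the best error of such programs. Take any semidefinite program with a fixed bounded feasible set and an objective that is affine in the sufficient statistics, and solve it to an arbitrarily small fixed tolerance. If its size is $\exp(o(n/\log^2n))$, the error it guarantees is at least that of Bayes-AMP. This holds for every prior with a second moment, every sampling ratio and every noise level. Programs of polynomial size come arbitrarily close to the bound, and programs of size $\exp(O(n))$ can beat it. Relaxations in the usual sense are strictly weaker: for binary signals, there is an interval of sampling ratios in which Bayes-AMP recovers the signal and no semidefinite relaxation of size $\exp(o(n/\log^2n))$ does so stably.
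\end{abstract}

\tableofcontents

\section{Introduction}

A statistician is given a design $X\in\R^{n\times p}$ and responses
\begin{equation}\label{eq:model}
y=X\beta_0+w ,
\end{equation}
with $n/p\to\delta$. She knows the noise level and the distribution $\pi$ of the rescaled coordinates of $\beta_0$, and wants to estimate $\beta_0$. Celentano and Montanari \cite{CM22} conjectured that no polynomial-time estimator has smaller mean square error than Bayes-AMP. They confirmed this, under a mild condition on the convex penalty $\rho$, for the estimators
\begin{equation}\label{eq:pls}
\widehat\beta\in\arg\min_\beta\Big\{\frac1n\|y-X\beta\|^2+\rho(\beta)\Big\},
\end{equation}
and showed that these often fall strictly short of Bayes-AMP.

Problem \eqref{eq:pls} is convex in $\beta$ itself. Much of the power of convex optimization comes from adding variables. With a variable that stands for $\beta\beta^\sT$ the loss becomes linear, and any prior knowledge, convex or not, can be relaxed to a semidefinite program. With exponentially many variables one can even carry out exhaustive search. This leads to the question that we answer here:
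\begin{itemize}
\item[]\emph{What is the smallest error of a convex program of less than exponential size? Can it beat Bayes-AMP, and can it match it?}
\end{itemize}
It can match Bayes-AMP, and up to nearly exponential size it cannot beat it. Two examples show that the way in which the program is set up matters.

\subsection{A surprise: Message passing beats every semidefinite relaxation}

Let $w=0$ and let $\beta_0$ be uniform on $\{\pm p^{-1/2}\}^p$. Exhaustive search recovers $\beta_0$ for every $\delta>0$. The linear program that replaces the vertices of the cube by the solid cube needs $\delta>1/2$ \cite{MR11}. Bayes-AMP succeeds when $\delta$ exceeds a threshold $\delta_\amp\approx0.48$.

One might expect stronger relaxations to reach $\delta_\amp$, and high levels of the sum-of-squares hierarchy to pass it. They do neither. We find $\delta_+>\delta_\amp$ such that, for $\delta\le\delta_+$, every semidefinite relaxation of size $\exp(o(n/\log^2n))$ has a spurious solution. It fits the data with vanishing loss and lies at constant distance from $\beta_0$. For $\delta_\amp<\delta\le\delta_+$, a linear-time iteration thus outperforms all of these relaxations.

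\subsection{An example: Convex regression with several copies of the parameter}

Now change \eqref{eq:pls} slightly. Fit $T+1$ vectors at once, with a jointly convex penalty, and report the last:
\begin{equation}\label{eq:copies}
(\widehat u_0,\dots,\widehat u_T)\in\arg\min_{u_0,\dots,u_T}\Big\{\sum_{k=0}^T\frac{\theta^k}n\|y-Xu_k\|^2+\rho(u_0,\dots,u_T)\Big\},\qquad\widehat\beta=\widehat u_T .
\end{equation}
For $T=0$, matching Bayes-AMP generically requires a certain Gaussian smoothing of $\pi$ to be log-concave \cite[Theorem 2]{CM22}. We show that for large fixed $T$ the gap can be made arbitrarily small for every prior, with a separable polyhedral penalty. Our lower bound says that no program of size $\exp(o(n/\log^2n))$ gains anything further.

\subsection{Summary of contributions}

\begin{enumerate}
\item We prove that convex programs of size $\exp(o(n/\log^2n))$ cannot beat Bayes-AMP (Theorem \ref{thm:lower}). This covers sum-of-squares relaxations of penalized least squares up to degree $o(n/\log^3n)$. No value of $(\delta,\sigma)$ is excluded, and the range of sizes is optimal up to the factor $\log^2n$.
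\item We prove that the bound is tight, already at polynomial size (Theorem \ref{thm:upper}).
\item We prove the strict separation between relaxations and Bayes-AMP described above (Theorem \ref{thm:gap}).
\item We show that the lower bound extends to every loss function and survives any post-processing of the solution (Section \ref{sec:beyond}).
\end{enumerate}
These results are unconditional. They establish the conjecture of \cite{CM22} for the convex programs of Definition \ref{def:program}. The conjecture for all polynomial-time algorithms remains open.

\subsection{Related literature}

Bayes-AMP is optimal among first order methods with a bounded number of iterations \cite{CMW20}. In the spiked Wigner model it is optimal among polynomial estimators of bounded degree \cite{MW25}, of degree $o(n^{1/60})$ \cite{Li26} and, under a stability condition, of degree $o(n)$ \cite{FJSW26}. Li \cite{Li26} conditions on a Gaussian channel tuned to the AMP fixed point, and so do we. We expose this channel by a variant of the conditioning technique of \cite{Bol14,BM11}. None of these works bounds semidefinite programs. In the other direction, Ivkov and Schramm \cite{IS24} simulate AMP by semidefinite programs whose constraints involve the data. Theorem \ref{thm:upper} is a simulation in which the data enter only through the least squares loss.

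Lower bounds on the size of general semidefinite relaxations begin with Lee, Raghavendra and Steurer \cite{LRS15}, who approximate a positive semidefinite factorization by low-degree squares. That low-degree indistinguishability should imply semidefinite lower bounds is the theme of \cite{BHK19,HKP17}. Exponential bounds were recently obtained for the matching polytope \cite{OAI26}, and nearly exponential ones for constraint satisfaction by Kothari and Lin \cite{KL26}. Kothari and Lin apply noise to one factor, factorize the result, and control its high-degree part. Our Lemma \ref{lem:smooth} is a Gaussian statement of that kind. We prove it in full, but do not claim the principle as new. These works concern combinatorial optimization and testing, while our subject is the exact value of an estimation error.

Hiding a vector as a negative spike of a Wishart matrix is an idea of Bandeira, Kunisky and Wein \cite{BKW20}. They used it to argue that certifying bounds on the Sherrington--Kirkpatrick Hamiltonian is hard, and a corresponding sum-of-squares lower bound was proved in \cite{GJJ20}. Theorem \ref{thm:gap} shows that an obstruction of this type moves the recovery threshold of a planted problem.

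\subsection{Notations}

We write $S_+^r$ for the cone of $r\times r$ positive semidefinite matrices, $\<A,B\>=\Tr(A^\sT B)$, and $\|\cdot\|_\op$, $\|\cdot\|_F$, $\|\cdot\|_\nuc$ for the operator, Frobenius and nuclear norms. ``With high probability'' (w.h.p.) means with probability tending to one as $p\to\infty$. Limits of random variables are in probability, and $o_P(1)$ is a term whose norm tends to zero in probability. We use freely that an $N\times p$ standard Gaussian matrix with $N\asymp p$ has operator norm $O(\sqrt p)$ outside an event of probability $e^{-\Omega(p)}$.

\section{Convex programs and the risk of Bayes-AMP}

We work in the random signal setting of \cite{CM22}. Fix $\delta\in(0,\infty)$, $\sigma\ge0$, and a law $\pi$ on $\R$ with finite second moment $s_2(\pi)$.
\begin{description}
\item[Assumption.] As $p\to\infty$, $n/p\to\delta$. The variables $X_{ij}\sim\normal(0,1)$, $\sqrt p\,\beta_{0j}\sim\pi$ and $w_i\sim\normal(0,\sigma^2)$ are independent.
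\end{description}

\subsection{The risk of Bayes-AMP}

For independent scalars $\beta\sim\pi$ and $g\sim\normal(0,1)$, let $\mmse(\tau^2)=\E\Var(\beta\mid\beta+\tau g)$. This is the Bayes risk in the \emph{sequence model}, in which one observes $\beta_0+\tau z$ with $z\sim\normal(0,I_p/p)$. The function $\mmse$ is nondecreasing, is smooth on $(0,\infty)$, and satisfies \cite[Propositions 7 and 9]{GWSV11}
\begin{equation}\label{eq:derivative}
\mmse'(\tau^2)=\tau^{-4}\,\E\big[\Var(\beta\mid\beta+\tau g)^2\big].
\end{equation}
The state evolution
\begin{equation}\label{eq:se}
\delta\tau_0^2=\sigma^2+s_2(\pi),\qquad\delta\tau_{k+1}^2=\sigma^2+\mmse(\tau_k^2)
\end{equation}
decreases to $\tau_*^2=\sup\{\tau^2:\delta\tau^2-\sigma^2\le\mmse(\tau^2)\}$. When $p\to\infty$ and then the number of iterations grows, the squared error of Bayes-AMP tends to
\[
\Ramp=\mmse(\tau_*^2)=\delta\tau_*^2-\sigma^2 ;
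\]
see \cite[Proposition 2.4]{CM22}.

\subsection{Convex programs}

The Gram matrix $\Gamma=\frac1n[X,y]^\sT[X,y]$ is a sufficient statistic. If we put $\lift(\beta)=\binom{\beta}{-1}\binom{\beta}{-1}^{\sT}$, then $\frac1n\|y-X\beta\|^2=\<\Gamma,\lift(\beta)\>$.

The \emph{size} of a convex set is the least $r$ such that the set is an affine image of the intersection of $S_+^r$ with an affine subspace. Size does not increase under affine maps, and it is subadditive under products and intersections. A linear inequality adds at most one to it.

\begin{definition}\label{def:program}
A \emph{convex program} is a nonempty compact convex set $\cK$, not depending on the data, of triples $(M,c,b)$, where $M$ is a symmetric matrix of order $p+1$, $c\in\R$ and $b\in\R^p$. It stands for the problem
\begin{equation}\label{eq:program}
\text{minimize}\quad\<\Gamma,M\>+c\quad\text{over }(M,c,b)\in\cK,\qquad\text{and output }b.
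\end{equation}
An \emph{$\eps$-minimizer} is a point of $\cK$ whose objective is within $\eps$ of the minimum. The error guaranteed at tolerance $\eps$ is
\[
\Err_\eps(\cK)=\max\big\{\|b-\beta_0\|^2:\ (M,c,b)\text{ is an $\eps$-minimizer}\big\}.
\]
A sequence $\{\cK_p\}$ is \emph{bounded} if $\|M\|_\nuc+|c|+\|b\|$ is bounded on $\cK_p$, uniformly in $p$.
\end{definition}

Boundedness fixes the scale of the objective to be that of \eqref{eq:pls}. The set $\cK_p$ may depend on $\pi,\delta,\sigma$ in any way. It need not be symmetric or efficiently constructible, and $b$ need not be related to $M$ in any particular way. Programs whose constraints depend on the data are not covered.

\subsection{The lower bound and its tightness}

\begin{theorem}\label{thm:lower}
Let $\{\cK_p\}$ be a bounded sequence of convex programs with $\log\size(\cK_p)=o(n/\log^2n)$.
\begin{enumerate}
\item[(i)] For all $\eps,\eps_0>0$, w.h.p.\ $\Err_\eps(\cK_p)\ge\Ramp-\eps_0$.
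\item[(ii)] For $\kappa>0$, let $\widehat b$ be the output of an exact minimizer of $\<\Gamma,M\>+c+\kappa\|b\|^2$ over $\cK_p$. For all $\kappa,\eps_0>0$, w.h.p.\ $\|\widehat b-\beta_0\|^2\ge\Ramp-\eps_0$.
\end{enumerate}
\end{theorem}

Both the tolerance in (i) and the ridge term in (ii) may be arbitrarily small constants. Some stability requirement of this kind is to be expected, since linear programs solved exactly can simulate circuits.

\begin{theorem}\label{thm:upper}
For every $\eps_0>0$ there are $\eps>0$ and a bounded sequence of convex programs of size $p^{O(1)}$ such that w.h.p.\ $\Err_\eps(\cK_p)\le\Ramp+\eps_0$. The programs express the estimator \eqref{eq:copies}, with $T,\theta$ independent of $p$ and with $\rho$ convex, polyhedral and separable over the $p$ coordinates.
\end{theorem}

Theorem \ref{thm:lower} is proved in Section \ref{sec:proof} and Theorem \ref{thm:upper} in Appendix \ref{app:upper}. Together they say:
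\begin{itemize}
\item[]\emph{From polynomial size up to size $\exp(o(n/\log^2n))$, the optimal error of convex programming is exactly the error of Bayes-AMP.}
\end{itemize}

\section{A gap between relaxations and Bayes-AMP}

In this section $\pi$ is uniform on $\{\pm1\}$ and $\sigma=0$. Put
\[
\delta_\amp=\sup_{\tau>0}\mmse(\tau^2)/\tau^2,
\]
so that $\Ramp=0$ for $\delta>\delta_\amp$. A \emph{relaxation} is a closed convex set $\cC_p$ of symmetric matrices, not depending on the data, that contains $\lift(\beta)$ for all $\beta\in\{\pm p^{-1/2}\}^p$. The estimate attached to $M\in\cC_p$ is $b(M)=-(M_{j,p+1})_{j\le p}$.

\begin{theorem}\label{thm:gap}
There are absolute constants $\delta_+>\delta_\amp$ and $c_0>0$ with the following property. Let $\delta\le\delta_+$, and let $\{\cC_p\}$ be relaxations with $\log\size(\cC_p)=o(n/\log^2n)$. For every $\eps>0$, w.h.p.\ there is a positive semidefinite $M\in\cC_p$ with $M_{p+1,p+1}=1$ such that
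\[
\<\Gamma,M\>\le\eps\qquad\text{and}\qquad\|b(M)-\beta_0\|\ge c_0 .
\]
\end{theorem}

The proof is in Appendix \ref{app:gap}. The separation persists under noise. If independent noise of variance $\sigma^2$ is added to $y$, the same $M$ has loss at most $\sigma^2+\eps+o_P(1)$, against $\sigma^2+o_P(1)$ for the truth. On the other hand, for $\delta>\delta_\amp$ we have $\tau_*^2\le\sigma^2/(\delta-\delta_\amp)$, so $\Ramp\to0$ as $\sigma\to0$.

\section{Subcritical spikes and the proof of the lower bound}\label{sec:proof}

The proof rests on two facts. A weak negative spike in a Wishart matrix cannot lower the value of a small convex program. And once the information available to Bayes-AMP is taken out of $\Gamma$, the rest of the signal is present only as such a spike.

\begin{definition}
A random vector $v\in\R^p$ is \emph{$(A,\theta)$-subcritical} if its coordinates are independent and centered, $|v_j|\le A/\sqrt p$, and
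\[
\sum_j\E v_j^2\le1-\theta,\qquad\delta p\sum_j(\E v_j^2)^2\le1-\theta .
\]
For a matrix $G$ with $p$ columns, put $G_v=G(I-vv^\sT)^{1/2}$ if $\|v\|\le1$, which holds w.h.p., and $G_v=G$ otherwise.
\end{definition}

\begin{proposition}\label{prop:blind}
Fix $A,\theta,\eps>0$, and sequences $N,r$ with $N/p\to\delta$ and $\log r=o(n/\log^2n)$. Let $G$ be an $N\times p$ standard Gaussian matrix, and let $v$ be $(A,\theta)$-subcritical and independent of $G$. Let $\cK$ be a nonempty compact convex set of pairs $(M,c)$, of size at most $r$, with $M$ symmetric of order $p$ and $\|M\|_\nuc+|c|\le A$. Put
\[
V(G)=\min_{(M,c)\in\cK}\big\{\<G^\sT G/n,M\>+c\big\}.
\]
Then $\P\big(V(G_v)<V(G)-\eps\big)\to0$, uniformly over $\cK$ and the law of $v$.
\end{proposition}

Say that a $\sigma$-field $\cF$ \emph{has noise level $\tau$} if it contains a sequence model observation $\beta_0+\tau z$, and the conditional law of $\beta_0$ given $\cF$ is its conditional law given that observation. In that case let $m=\E[\beta_0\mid\cF]$. Then $\|\beta_0-m\|^2\to\mmse(\tau^2)$, and
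\begin{equation}\label{eq:orth}
\<e,\beta_0-m\>\to0\quad\text{if $\|e\|=O_P(1)$ and $e$ is independent of $\beta_0$ given $\cF$.}
\end{equation}
Indeed, given $\cF$ and $e$, the second moment is at most $\|e\|^2\max_j\Var(\beta_{0j}\mid\cF)$, and the maximum of $p$ i.i.d.\ integrable variables is $o_P(p)$.

\begin{proposition}\label{prop:decomp}
Assume $\tau_*>0$ and fix $\eps>0$. There are constants $\tau\ge\tau_*$ and $A,\theta>0$ such that $(\beta_0,\Gamma)$ can be constructed jointly with:
\begin{enumerate}
\item[(a)] a $\sigma$-field $\cF$ of noise level $\tau$, an $\cF$-measurable symmetric matrix $H$ of order $p+1$, and an $\cF$-measurable orthogonal projector $P$ on $\R^p$;
\item[(b)] a vector $v$, determined by $\beta_0$ and $\cF$, whose law given $\cF$ is w.h.p.\ $(A,\theta)$-subcritical;
\item[(c)] an $N\times p$ standard Gaussian matrix $G$ independent of $(\beta_0,\cF)$, with $n-N$ constant,
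\end{enumerate}
in such a way that w.h.p.\ $\big\|\Gamma-H-(PG_v^\sT G_vP/n)\oplus0\big\|_\op\le\eps$.
\end{proposition}

These propositions are proved in Appendices \ref{app:blind} and \ref{app:decomp}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
If $\tau_*=0$ then $\Ramp=0$ and there is nothing to prove. Otherwise apply Proposition \ref{prop:decomp} with a small $\eps_1$, and define
\[
\Gamma^1=H+(PG_v^\sT G_vP/n)\oplus0,\qquad\Gamma^0=H+(PG^\sT GP/n)\oplus0 .
\]
Let $\mathsf{val}(\cdot)$ be the value of \eqref{eq:program} as a function of the Gram matrix. Let $x^0=(M^0,c^0,b^0)$ be the minimizer of least Euclidean norm for $\Gamma^0$. It is determined by $\cF$ and $G$, so it is independent of $\beta_0$ given $\cF$. We show that it is nearly optimal for $\Gamma$.

Write $\bar M$ for the upper left $p\times p$ block of $M$. Conditionally on $\cF$, apply Proposition \ref{prop:blind} to the image of $\cK_p$ under $(M,c,b)\mapsto(P\bar MP,\,c+\<H,M\>)$. This image is w.h.p.\ bounded by a constant, because $\|H\|_\op\le\|\Gamma\|_\op+\|G\|_\op^2/n+\eps_1$. We obtain
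\begin{equation}\label{eq:values}
\mathsf{val}(\Gamma^0)\le\mathsf{val}(\Gamma^1)+\eps_1\quad\text{w.h.p.}
\end{equation}
Next, $G_v=G(I-avv^\sT)$ for some $a\in[0,1]$. With $W=G^\sT G/n$ and $M'=P\bar M^0P$,
\[
\<\Gamma^1-\Gamma^0,M^0\>=-2a\,v^\sT WM'v+a^2(v^\sT Wv)(v^\sT M'v).
\]
If $D$ is a fixed matrix and $v$ is subcritical, the singular value decomposition gives $\E|v^\sT Dv|\le A^2\|D\|_\nuc/p$. Applying this given $(\cF,G)$, we find $\<\Gamma^1-\Gamma^0,M^0\>\to0$. Let $C$ bound $\|M\|_\nuc$ on $\cK_p$. By \eqref{eq:values}, w.h.p.
\[
\<\Gamma,M^0\>+c^0\le\mathsf{val}(\Gamma^0)+(C+1)\eps_1\le\mathsf{val}(\Gamma)+(2C+2)\eps_1 .
\]
For $\eps_1=\eps/(2C+2)$, the point $x^0$ is therefore w.h.p.\ an $\eps$-minimizer. By \eqref{eq:orth},
\[
\|b^0-\beta_0\|^2=\|b^0-m\|^2+\|\beta_0-m\|^2+o_P(1)\ge\mmse(\tau^2)+o_P(1).
\]
Since $\tau\ge\tau_*$, this proves (i).

For (ii), apply (i) to the set of $(M,c',b)$ such that $c+\kappa\|b\|^2\le c'\le C'$ for some $(M,c,b)\in\cK_p$, where $C'$ is a large constant. By a Schur complement its size is $\size(\cK_p)+O(p)$. By strong convexity, all of its $\eps$-minimizers satisfy $\kappa\|b-\widehat b\|^2\le\eps$. Now take $\eps$ small.
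\end{proof}

\section{Beyond mean square error}\label{sec:beyond}

The square loss entered the proof of (i) only in its last display. The rest of the proof shows the following.

\begin{corollary}
In the setting of Theorem \ref{thm:lower}, fix $\eps>0$. There is a random $x^0\in\cK_p$ which is w.h.p.\ an $\eps$-minimizer, and which has the same joint law with $\beta_0$ as the output of some randomized procedure applied to $\beta_0+\tau_*z$.
\end{corollary}

\begin{proof}
The case $\tau_*=0$ is trivial. Otherwise, the point $x^0$ above is independent of $\beta_0$ given an observation $\beta_0+\tau z$ with $\tau\ge\tau_*$. Such an observation can be produced from $\beta_0+\tau_*z$ by adding noise.
\end{proof}

Thus, for any loss, no function of $x^0$ has risk below the Bayes risk of the sequence model at noise level $\tau_*$, however expensive that function is to compute.

\section{Examples}

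\subsection{Penalized least squares}
The estimator \eqref{eq:pls}, restricted to a large ball, corresponds to the constraints $M\succeq\lift(b)$, $\Tr M\le C$ and $\rho(b)\le c\le C$, where $\rho$ is normalized to have minimum zero on the ball. The size is polynomial for the Lasso, the elastic net, SLOPE and box constraints. Penalties that depend on $M$ as well as on $b$ are allowed too.

\subsection{The sum-of-squares hierarchy}
Let $\pi$ have finite support $\mathcal S$. Let $\widetilde\E$ range over the pseudo-expectations of degree $d$ on $(\mathcal S/\sqrt p)^p$, possibly subject to polynomially many further constraints that do not involve the data. For a polynomial penalty $\rho$ of degree at most $d$, convex or not, the triples $(\widetilde\E\,\lift(\beta),\widetilde\E\rho(\beta),\widetilde\E\beta)$ form a program of size $p^{O(d)}$. If $\widetilde\E\rho(\beta)$ is bounded, Theorem \ref{thm:lower} applies for $d=o(n/\log^3n)$. Theorem \ref{thm:gap} applies to the hierarchy on the cube for the same degrees.

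\subsection{Exhaustive search}
Let $\cK_p$ be the convex hull of the triples $(\lift(\beta),0,\beta)$ with $\beta\in(\mathcal S/\sqrt p)^p$. Its size is at most $|\mathcal S|^p$. Let $\sigma=0$. Since $\P(\chi_n^2\le an)\le(ea)^{n/2}$, a union bound gives $a>0$ such that w.h.p.\ $\|X(\beta-\beta_0)\|^2\ge an\|\beta-\beta_0\|^2$ for all these $\beta$. By Jensen's inequality, $\Err_\eps(\cK_p)\le\eps/a$. This holds for every $\delta>0$, whereas $\Ramp>0$ for small $\delta$ if $|\mathcal S|\ge2$. So Theorem \ref{thm:lower} fails at size $\exp(O(n))$.

\appendix

\section{Smoothing positive semidefinite functions}

Equip $\R^d$ with the standard Gaussian measure. For a matrix-valued function $F$, let $\|F\|_q$ be the $L^q$ norm of $\|F\|_F$. The Ornstein--Uhlenbeck semigroup
\[
\mathcal T_tF(z)=\E_gF\big(e^{-t}z+\sqrt{1-e^{-2t}}\,g\big),\qquad g\sim\normal(0,I_d),
\]
multiplies the Hermite component of degree $k$ by $e^{-tk}$. It contracts each $L^q$ and preserves the semidefinite order. No constant in this appendix depends on $d$.

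\begin{lemma}\label{lem:smooth}
For each $t\in(0,1]$ there is $C_t<\infty$ with the following property. Let $B:\R^d\to S_+^r$ be measurable with $B\preceq I$, and let $L\ge2+\log r$. Then there is a polynomial map $S:\R^d\to S_+^r$, of degree at most $C_tL\log^2L$, with $\|\mathcal T_tB-S\|_4\le e^{-L}$.
\end{lemma}

The point is that $S$ is positive semidefinite everywhere, including at inputs that are very atypical for the Gaussian measure. We first need a linear approximation result, whose proof follows the approach of \cite{EI20}.

\begin{lemma}\label{lem:approx}
For each $t>0$ there is $\vartheta_t<1$ such that, for every matrix-valued $F\in L^8$ and integer $K\ge1$, some polynomial $\widetilde F$ of degree less than $K$ satisfies $\|\mathcal T_tF-\widetilde F\|_8\le\vartheta_t^K\|F\|_8$.
\end{lemma}

\begin{proof}
By density we may take $F$ to be a polynomial, with Hermite components $F_k$. By Weissler's theorem \cite{Wei79}, $\|\sum_k\zeta^kF_k\|_8\le\|F\|_8$ for all $\zeta$ in the lens
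\[
\Omega=\big\{\zeta\in\mathbb C:\ |\zeta\pm3i/\sqrt7|<4/\sqrt7\big\}\supset(-1,1).
\]
The theorem is stated for scalar $F$. It extends to matrices by pairing $F$ with an independent complex Gaussian matrix.

Consider $\zeta\mapsto\sum_k\zeta^kF_k$ as a map into the quotient of $L^8$ by the polynomials of degree less than $K$. It is holomorphic, bounded by $\|F\|_8$ on $\Omega$, and vanishes to order $K$ at $0$. Let $\phi$ map $\Omega$ conformally onto the unit disc with $\phi(0)=0$. By the Schwarz lemma, the norm at $\zeta=e^{-t}$ is at most $|\phi(e^{-t})|^K\|F\|_8$. Take the real part of a best approximation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
We take a square root, use the noise to test whether it has low degree, and start again on the part that fails the test. The schedule of tests is borrowed from the biased coin algorithm of Grossman and Moshkovitz \cite{GM16}.

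\medskip\noindent\textbf{Step 1: Noise acts on a factor as a death process.}
Let $R$ be a bounded function whose values are matrices with $r$ rows. Expand $g\mapsto R(e^{-u}z+\sqrt{1-e^{-2u}}\,g)$ in the orthonormal Hermite polynomials $h_\alpha(g)$. Let $D_{u,j}R(z)$ be the matrix formed by placing the coefficients with $|\alpha|=j$ side by side. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\mathcal T_u(RR^\sT)=\sum_{j\ge0}(D_{u,j}R)(D_{u,j}R)^\sT .
\end{equation}
With $\lambda=1-e^{-2u}$, the addition formula for Hermite polynomials reads
\begin{equation}\label{eq:addition}
h_\gamma\big(\sqrt{1-\lambda}\,z+\sqrt\lambda\,g\big)=\sum_{\alpha\le\gamma}\Big[\binom\gamma\alpha\lambda^{|\alpha|}(1-\lambda)^{|\gamma-\alpha|}\Big]^{1/2}h_{\gamma-\alpha}(z)h_\alpha(g).
\end{equation}
Let $\nu_R(k)$ be the squared $L^2$ norm of the component of $R$ of degree $k$. Terms of \eqref{eq:addition} with different $(\gamma,\alpha)$ are orthogonal, so
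\begin{equation}\label{eq:death}
\nu_{D_{u,j}R}(k-j)=\binom kj\lambda^j(1-\lambda)^{k-j}\nu_R(k).
\end{equation}
Thus the degree behaves like a number of particles, each of which dies with probability $\lambda$, and $j$ counts the deaths.

\medskip\noindent\textbf{Step 2: One attempt.}
Choose the integer $m_*$ with $16L\le2^{m_*}<32L$, and set
\[
s=2^{-m_*-2}t,\qquad\Delta=48m_*/s,\qquad\lambda_m=1-\exp(-2^{m+1}s).
\]
An \emph{attempt} on a bounded $Q:\R^d\to S_+^r$ starts from $R_{-1}=Q^{1/2}$ and has stages $m=0,\dots,m_*$. Stage $m$ lasts for time $2^ms$ and produces
\[
R_m=\big(D_{2^ms,j}R_{m-1}\big)_{j\le\lambda_mm\Delta},\qquad Q_m=\mathcal T_{2^ms}(R_{m-1}R_{m-1}^\sT)-R_mR_m^\sT .
\]
We call the $Q_m$ \emph{rejects}. They are positive semidefinite by \eqref{eq:parseval}. Write $|Q|_\infty=\sup_z\|Q(z)\|_\op$ and $|Q|_1=\E\Tr Q$. Both $Q_m$ and $R_mR_m^\sT$ are dominated by a smoothing of $Q$, so neither norm is larger for them than for $Q$. We claim that moreover
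\begin{equation}\label{eq:rejects}
|Q_0|_\infty\le\tfrac14|Q|_\infty,\qquad|Q_m|_1\le e^{-3\cdot2^m}|Q|_1\quad(m\ge1).
\end{equation}

For the first bound let $a=|Q|_\infty^{1/2}$. Then $Q\preceq aQ^{1/2}$ and $R_0=\mathcal T_s(Q^{1/2})$. Hence $Q_0\preceq aR_0-R_0^2\preceq(a^2/4)I$.

For the second, start $k$ particles, and kill each survivor in stage $m$ with probability $\lambda_m$. Say that stage $m$ is passed if it has at most $\lambda_mm\Delta$ deaths. By \eqref{eq:death},
\[
|Q_m|_1=\sum_k\nu_{Q^{1/2}}(k)\,\P_k(\text{stage $m$ is the first that is not passed}),\qquad\sum_k\nu_{Q^{1/2}}(k)=|Q|_1 .
\]
Condition on the number $k'$ of particles alive at the start of stage $m-1$. A binomial variable $Y$ with mean $\mu$ satisfies $\P(Y\le x)\le e^{-(\mu-x)^2/(2\mu)}$ for $x\le\mu$, and $\P(Y\ge x)\le e^{-(x-\mu)^2/(2x)}$ for $x\ge\mu$. If $k'\ge(m-\frac12)\Delta$, stage $m-1$ is passed with probability at most $\exp(-\lambda_{m-1}\Delta/(8m))$. If $k'<(m-\frac12)\Delta$, stage $m$ is failed with probability at most $\exp(-\lambda_m\Delta/(8m))$. Since $\lambda_m\ge\lambda_{m-1}\ge2^{m-1}s$, both bounds are at most $e^{-3\cdot2^m}$. This proves \eqref{eq:rejects}.

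\medskip\noindent\textbf{Step 3: Restarting.}
Start an attempt on $B$ at time $0$. Whenever a reject is produced before time $t/2=2^{m_*+1}s$, start an attempt on it at once. The remaining rejects are called \emph{leftovers}. An attempt lasts $(2^{m_*+1}-1)s<t/2$, so everything ends before time $t$. Smooth each leftover, and the final square $R_{m_*}R_{m_*}^\sT$ of each attempt, for the time that remains until $t$. By the semigroup property the results add up to $\mathcal T_tB$.

Give a function $Q$ produced at time $is$ the weight $e^{i/4}(|Q|_\infty|Q|_1)^{1/2}$. The reject $Q_m$ appears $(2^{m+1}-1)s$ after its attempt starts. By \eqref{eq:rejects}, the total weight of the rejects of $Q$ is at most the weight of $Q$ times
\[
\tfrac12e^{1/4}+\sum_{m\ge1}e^{-2^m}<1 .
\]
So the leftovers have total weight at most that of $B$, which is at most $\sqrt r$. They all have $i\ge32L$, and $|Q|_1\le(r|Q|_\infty|Q|_1)^{1/2}$. Their total contribution $E$ to $\mathcal T_tB$ therefore has $|E|_1\le re^{-8L}$. Since $0\preceq E\preceq I$,
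\[
\|E\|_4^4\le r|E|_1\le e^{-6L},\qquad\text{and so}\qquad\|E\|_4\le e^{-L}/2 .
\]

\medskip\noindent\textbf{Step 4: The final squares are close to polynomials.}
An attempt is determined by its starting time and those of its ancestors, so there are at most $2^{64L}$ attempts. In each of them $R_{m_*}=(D_{t/4,j}R)_{j\le J}$, where $RR^\sT\preceq I$ and
\[
J=\lambda_{m_*}m_*\Delta\le96\,m_*^22^{m_*}=O(L\log^2L).
\]
By \eqref{eq:addition}, $D_{2u,j}=(1+e^{-2u})^{j/2}\,\mathcal T_uD_{u,j}$. With \eqref{eq:parseval}, this gives $R_{m_*}=\mathcal T_{t/8}F$ for some $F$ with $\|F\|_F\le2^{J/2}\sqrt r$ everywhere. Lemma \ref{lem:approx} provides a polynomial $\widetilde R$ of degree less than $K$ with
\[
\|R_{m_*}-\widetilde R\|_8\le\eta:=\vartheta_{t/8}^K2^{J/2}\sqrt r,\qquad\text{whence}\qquad\|R_{m_*}R_{m_*}^\sT-\widetilde R\widetilde R^\sT\|_4\le\eta(2\sqrt r+\eta).
\]
Take $K$ to be a large multiple of $L\log^2L$, depending only on $t$, so that the last quantity is at most $2^{-64L}e^{-L}/2$. Let $S$ be the sum over all attempts of $\widetilde R\widetilde R^\sT$, smoothed for the remaining time. It is positive semidefinite, it has degree less than $2K$, and $\|\mathcal T_tB-S\|_4\le e^{-L}$.
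\end{proof}

\section{Proof of Proposition \ref{prop:blind}}\label{app:blind}

The first lemma combines the factorization theorem of \cite{GPT13} with a rescaling of the kind in \cite{BDP15}.

\begin{lemma}\label{lem:factor}
Let $\cK$ have size at most $r$. Let $f_x(z)\in[0,1]$ be affine in $x\in\cK$ and measurable in $z$. Then $f_x(z)=\<A_x,B(z)\>$ for positive semidefinite matrices of order at most $r+1$, with $\Tr A_x\le r+1$, $\Tr B(z)\le1$ and $B$ measurable.
\end{lemma}

\begin{proof}
Passing to a face of $S_+^r$, we may assume that the affine section describing $\cK$ contains a positive definite matrix. Choose a preimage $Y_x$ of each $x$. By semidefinite duality, a nonnegative affine function on $\cK$ has the form $\<Y_x,Z\>+\mu$ with $Z\succeq0$ and $\mu\ge0$. This gives a factorization with $A_x=Y_x\oplus1$.

Compress all matrices to the span of the ranges of the $B(z)$. Some finite average of the $B(z)$ is now positive definite, so the $A_x$ are bounded. Compress again, to the span of the ranges of the $A_x$. Let $\bar A\succ0$ maximize the determinant on the closed convex hull of the $A_x$. First order optimality gives $\Tr(\bar A^{-1}A_x)\le r+1$, and $\<\bar A,B(z)\>\le1$ because $f\le1$. Conjugate $A_x$ by $\bar A^{-1/2}$ and $B(z)$ by $\bar A^{1/2}$. Finally, replace $B(z)$ by the matrix of least Frobenius norm with the required properties, which is a measurable choice.
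\end{proof}

\begin{lemma}\label{lem:lowdeg}
Let $G,v$ be as in Proposition \ref{prop:blind}, and let $K=o(n)$. There is $C=C(\theta)$ such that, for $p$ large uniformly in the law of $v$, every polynomial $e$ of degree at most $2K$ satisfies $\E\,e(G_v)\le C(\E\,e(G)^2)^{1/2}$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz it suffices to bound $\sum_{|\alpha|\le2K}(\E h_\alpha(G_v))^2$. We use the computation of \cite{BKW20}. For fixed $v$ in the unit ball, the generating function of the Hermite moments is
\[
\E\exp\big(\<\Theta,G_v\>-\|\Theta\|_F^2/2\big)=\exp\big(-\|\Theta v\|^2/2\big).
\]
Hence, for two such vectors, $\sum_\alpha x^{|\alpha|}\,\E h_\alpha(G_v)\,\E h_\alpha(G_{v'})=(1-x^2\<v,v'\>^2)^{-N/2}$ as power series in $x$. Now let $v'$ be an independent copy of $v$. Replacing vectors of norm above one by zero only decreases $\<v,v'\>^{2k}$. So the sum to be bounded is at most
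\begin{equation}\label{eq:lowdeg}
1+\sum_{k=1}^K\frac{(N/2+k)^k}{k!}\,\E\<v,v'\>^{2k}.
\end{equation}
The variable $Y=\sqrt p\<v,v'\>$ is a sum of independent centered terms bounded by $A^2/\sqrt p$, and its variance is at most $(1-\theta)/\delta$. Put $s^2=(1-\theta/2)/\delta$. For large $p$ and all $|\lambda|\le\sqrt{2K}/s=o(\sqrt p)$ we then have $\E e^{\lambda Y}\le e^{\lambda^2s^2/2}$. The inequality $Y^{2k}\le(2k/(e\lambda))^{2k}e^{\lambda|Y|}$ with $\lambda=\sqrt{2k}/s$ gives $\E Y^{2k}\le2(2ks^2/e)^k$. Since $k!\ge(k/e)^k$, the $k$th term of \eqref{eq:lowdeg} is at most $2\big((N+2k)s^2/p\big)^k\le2(1-\theta/4)^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blind}]
All constants below are uniform in $\cK$ and in the law of $v$. On the set $\{\|G\|_\op\le C\sqrt n\}$, the function $V$ is $O(n^{-1/2})$-Lipschitz in Frobenius norm. By Gaussian concentration for a Lipschitz extension, there is a number $\bar V=O(1)$ such that the event
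\[
\cG=\big\{\|G\|_\op\le C\sqrt n,\ |V(G)-\bar V|\le\eps/4\big\}
\]
has probability $1-e^{-\Omega(n)}$. For $x=(M,c)\in\cK$ define the quadratic polynomial
\[
f_x(G)=\<G^\sT G/n,M\>+c-\bar V+\eps/4 .
\]
It is nonnegative and bounded by a constant on $\cG$. Also
\[
\mathcal T_tf_x(G)-f_x(G)=(1-e^{-2t})\<(NI-G^\sT G)/n,M\>.
\]
Fix $t>0$ so small that this is at most $\eps/4$ in absolute value whenever $\|G\|_\op\le C\sqrt n$.

By Lemma \ref{lem:factor}, $f_x\mathbf 1_\cG=\<A_x,B\>$ with $\Tr A_x=O(r)$ and $0\preceq B\preceq I$. Apply Lemma \ref{lem:smooth} with $L=10\log(rn)$. The resulting $S$ has degree at most $K$, for some $K\ge2$ with $K=o(n)$. Define the polynomials
\[
e_x=\mathcal T_tf_x-\<A_x,S\>=\<A_x,\mathcal T_tB-S\>+\mathcal T_t(f_x\mathbf 1_{\cG^c}).
\]
The first expression shows that $e_x$ has degree at most $K$, and that $\mathcal T_tf_x\ge e_x$ \emph{everywhere}. The second shows that $\|e_x\|_4=O(re^{-L})+e^{-\Omega(n)}=O(re^{-L})$.

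The set $\cK$ has dimension at most $r^2$, so the $e_x$ span a space of dimension $d_0=O(r^2)$. Among them choose a basis $e_{x_1},\dots,e_{x_{d_0}}$ whose determinant is at least half of the supremum in absolute value. By Cramer's rule, every $e_x$ has coefficients in $[-2,2]$ in this basis. Applying Lemma \ref{lem:lowdeg} to each $e_{x_i}^2$,
\[
\E\sup_xe_x(G_v)^2\le4d_0\sum_i\E\,e_{x_i}(G_v)^2=O(r^6e^{-2L})\to0 .
\]
So w.h.p.\ $\mathcal T_tf_x(G_v)\ge-\eps/4$ for all $x$. On $\cG$ we have $\|G_v\|_\op\le C\sqrt n$, and therefore $f_x(G_v)\ge-\eps/2$ for all $x$. That is, $V(G_v)\ge\bar V-3\eps/4\ge V(G)-\eps$.
\end{proof}

\section{Proof of Proposition \ref{prop:decomp}}\label{app:decomp}

Let $\mathsf W(N,\Sigma)$ be the law of $Z^\sT Z$, where $Z$ has $N$ independent $\normal(0,\Sigma)$ rows. We use one step of Bartlett's decomposition. If $q^\sT\Sigma q>0$, then $\mathsf W(N,\Sigma)$ is the law of
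\begin{equation}\label{eq:bartlett}
uu^\sT+W',\qquad u=\frac{\chi\,\Sigma q}{\sqrt{q^\sT\Sigma q}}\pm(\Sigma')^{1/2}g,\qquad\Sigma'=\Sigma-\frac{\Sigma qq^\sT\Sigma}{q^\sT\Sigma q},
\end{equation}
where $\chi^2\sim\chi_N^2$, $g\sim\normal(0,I)$ and $W'\sim\mathsf W(N-1,\Sigma')$ are independent, and either sign may be used. To see this, regress the columns of $Z$ on $Zq$, and rotate $\R^N$ so that $Zq$ lies along the first axis.

\medskip\noindent\textbf{Step 1: A Gaussian channel and a sequence of directions.}
Let $g_0,g_1,\dots$ be standard Gaussian vectors in $\R^p$, independent of each other and of $\beta_0$. With $\tau_k$ as in \eqref{eq:se}, define $a_k\ge0$ and $h_k$ by
\[
\delta a_0^2=\tau_0^{-2},\qquad\delta a_k^2=\tau_k^{-2}-\tau_{k-1}^{-2},\qquad h_k=a_k\beta_0+g_k/\sqrt{\delta p}.
\]
Then $\cF_k=\sigma(h_0,\dots,h_k)$ has noise level $\tau_k$. Let $m_k=\E[\beta_0\mid\cF_k]$. Set $P_0=I$ and
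\[
q_{k+1}=P_km_k/\|P_km_k\|,\qquad P_{k+1}=P_k-q_{k+1}q_{k+1}^\sT .
\]
If $P_km_k=0$, let $q_{k+1}$ be any $\cF_k$-measurable unit vector in the range of $P_k$. Put
\[
\xi_k=P_k\beta_0,\qquad S_k=\sigma^2+\|\xi_k\|^2,\qquad\alpha_k=\<q_k,\beta_0\>,\qquad\Sigma_k=P_k-\xi_k\xi_k^\sT/S_k .
\]
Since $P_{k+1}m_k=0$ and $q_1,\dots,q_{k+1}$ are $\cF_k$-measurable, \eqref{eq:orth} gives
\begin{equation}\label{eq:xi}
\xi_{k+1}=\beta_0-m_k+o_P(1),\qquad\alpha_{k+1}=\|P_km_k\|+o_P(1).
\end{equation}
By \eqref{eq:se}, $S_k\to\delta\tau_k^2>0$ for every $k\ge0$. Also $\alpha_k^2=S_{k-1}-S_k$, and $\alpha_k\ge-o_P(1)$. Hence
\begin{equation}\label{eq:alpha}
\alpha_k/\sqrt{S_{k-1}S_k}\to a_k\qquad(k\ge1).
\end{equation}

\medskip\noindent\textbf{Step 2: Constructing the Gram matrix.}
Given $\beta_0$, we need $n\Gamma\sim\mathsf W(n,\Sigma)$ with $\Sigma=\left(\begin{smallmatrix}I&\beta_0\\\beta_0^\sT&S_0\end{smallmatrix}\right)$. Apply \eqref{eq:bartlett} with the last coordinate vector as $q$, and with $g_0$ as the Gaussian vector. This leaves the covariance $\Sigma_0\oplus0$. Then apply it with $(q_k,g_k)$ for $k=1,\dots,T$. This is legitimate because $q_k$ depends only on $\beta_0,g_0,\dots,g_{k-1}$. We have
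\[
\Sigma_{k-1}q_k=\frac{S_kq_k-\alpha_k\xi_k}{S_{k-1}},\qquad q_k^\sT\Sigma_{k-1}q_k=\frac{S_k}{S_{k-1}},
\]
and substitution shows that step $k$ leaves the covariance $\Sigma_k$. The steps require $S_k>0$, which holds w.h.p. If some $S_k$ vanishes, we draw the remaining Wishart matrix directly. Otherwise we obtain
\begin{equation}\label{eq:gram}
n\Gamma=u_0u_0^\sT+\Big(\sum_{k=1}^Tu_ku_k^\sT+\Sigma_T^{1/2}G^\sT G\,\Sigma_T^{1/2}\Big)\oplus0,
\end{equation}
where $G$ is an independent standard Gaussian matrix with $N=n-T-1$ rows.

The matrix $\Sigma_k^{1/2}-P_k$ has rank and norm at most one, and is independent of $g_k$. Using this, $\chi/\sqrt n\to1$ and \eqref{eq:alpha}, we get
\[
\frac{u_0}{\sqrt n}=\big(h_0,\sqrt\delta\,\tau_0\big)+o_P(1),\qquad\frac{u_k}{\sqrt n}=\frac{\tau_k}{\tau_{k-1}}\,q_k-P_kh_k+o_P(1)\quad(k\ge1).
\]
The leading terms are $\cF_T$-measurable. Let $H$ be the sum of their outer products, padded with zeros as in \eqref{eq:gram}. Set $\cF=\cF_T$, $\tau=\tau_T$, $P=P_T$ and $\bar v=\xi_T/\sqrt{S_T}$. Since $\Sigma_T^{1/2}=(I-\bar v\bar v^\sT)^{1/2}P$,
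\begin{equation}\label{eq:almost}
\big\|\Gamma-H-(PG_{\bar v}^\sT G_{\bar v}P/n)\oplus0\big\|_\op\to0 .
\end{equation}

\medskip\noindent\textbf{Step 3: The spike is nearly subcritical.}
Let $\bar\beta$ be $\beta_0$ with its coordinates clipped to $[-A_0/\sqrt p,A_0/\sqrt p]$, and define
\[
v=(1-\theta)\,\frac{\bar\beta-\E[\bar\beta\mid\cF]}{\sqrt\delta\,\tau_T}.
\]
Given $\cF$, its coordinates are independent, centered and $O(p^{-1/2})$. Clipping does not increase variances. So the law of large numbers and \eqref{eq:derivative} give
\begin{align*}
\sum_j\E[v_j^2\mid\cF]&\le(1-\theta)^2\,\frac{\mmse(\tau_T^2)}{\delta\tau_T^2}+o_P(1),\\
\delta p\sum_j\E[v_j^2\mid\cF]^2&\le(1-\theta)^4\,\frac{\mmse'(\tau_T^2)}{\delta}+o_P(1).
\end{align*}
The first ratio is at most one, since $\mmse(\tau_T^2)\le\delta\tau_{T+1}^2\le\delta\tau_T^2$. The function $x\mapsto\delta x-\sigma^2-\mmse(x)$ vanishes at $\tau_*^2$ and is positive to the right of it, so $\mmse'(\tau_*^2)\le\delta$. For fixed $\theta$ and large $T$, the second ratio is therefore at most $1/(1-\theta)$. This proves (b).

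Finally, \eqref{eq:xi} gives $\bar v=(\beta_0-m_{T-1})/(\sqrt\delta\,\tau_T)+o_P(1)$. Moreover $\|m_T-m_{T-1}\|^2\to\mmse(\tau_{T-1}^2)-\mmse(\tau_T^2)$, which tends to zero as $T\to\infty$. By taking $\theta$ small, and then $T$ and $A_0$ large, we can make $\|v-\bar v\|$ w.h.p.\ smaller than any given constant. For vectors in the unit ball,
\[
\big\|(I-vv^\sT)^{1/2}-(I-\bar v\bar v^\sT)^{1/2}\big\|_\op\le(2\|v-\bar v\|)^{1/2}.
\]
The proposition now follows from \eqref{eq:almost}.\hfill$\square$

\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

Write $\ell(u)=\|y-Xu\|^2/n$ and $g(u)=X^\sT(y-Xu)/n$. We work on the event $\|\Gamma\|_\op\le C_0$, which holds w.h.p.\ for a suitable constant. All estimates are uniform in $p$ on this event. A coordinatewise map is understood to act on the coordinates multiplied by $\sqrt p$, with the result divided by $\sqrt p$.

\medskip\noindent\textbf{Step 1: Bayes-AMP as a chain of ridge regressions.}
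By \cite[Proposition 2.4 and its proof]{CM22}, there are an integer $T$, constants $\mathsf b_k$ and Lipschitz coordinatewise maps $\eta_k$ such that the iteration
\[
z^k=g(\beta^k)+\mathsf b_kz^{k-1},\qquad\beta^{k+1}=\eta_k(\beta^k+z^k),\qquad\beta^0=z^{-1}=0,
\]
satisfies $\|\beta^T-\beta_0\|^2\le\Ramp+\eps_0/3$ w.h.p. Thus $\beta^k=\phi_k(g(\beta^0),\dots,g(\beta^{k-1}))$ for Lipschitz coordinatewise maps $\phi_k$, with $\phi_0=0$. For $\lambda>0$ define recursively
\[
a_k=\phi_k\big(\lambda(u_0^*-a_0),\dots,\lambda(u_{k-1}^*-a_{k-1})\big),\qquad u_k^*=\arg\min_u\big\{\ell(u)+\lambda\|u-a_k\|^2\big\}.
\]
Optimality gives $\lambda(u_k^*-a_k)=g(u_k^*)$ and $\|u_k^*-a_k\|\le\|g(a_k)\|/\lambda$. The map $g$ is $C_0$-Lipschitz and $\|g(0)\|\le C_0$. By induction, both $a_k$ and $u_k^*$ are within $O(1/\lambda)$ of $\beta^k$. Fix $\lambda$ so that w.h.p.\ $\|u_T^*-\beta_0\|^2\le\Ramp+2\eps_0/3$. Unwinding the recursion, $a_k=F_k(u^*_{<k})$ for Lipschitz coordinatewise maps $F_k$ that do not depend on the data.

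\medskip\noindent\textbf{Step 2: One convex penalty.}
Let $\theta>0$ be small, and let $\Lambda=\{x\in\theta\mathbb Z:|x|\le\sqrt p/\theta\}$. For $u=(u_0,\dots,u_T)$ define
\[
\rho(u)=\min\ \lambda\sum_{k=0}^T\theta^k\,\E\|U_k-F_k(U_{<k})\|^2 .
\]
The minimum is over random $U=(U_0,\dots,U_T)$ with entries in $\Lambda/\sqrt p$ and $\E U=u$, and it is $\infty$ if there are none. Here and below, $\E$ averages over $U$ only. The objective and the constraint depend linearly on the $p$ coordinate marginals of $U$, each of which is a law on $|\Lambda|^{T+1}$ points. So $\rho$ is convex, separable and polyhedral, and it is described by a linear program in $p|\Lambda|^{T+1}=p^{O(1)}$ variables.

\medskip\noindent\textbf{Step 3: Approximate minimizers follow the chain.}
Let $u$ minimize \eqref{eq:copies} to within $\eps=\theta^{T+1}$, and let $U$ attain $\rho(u)$. Put
\[
J_k(U)=\ell(\E U_k)+\lambda\E\|U_k-F_k(U_{<k})\|^2\ge0 .
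\]
Then $U$ minimizes $\sum_k\theta^kJ_k$ to within $\eps$. Write $o_\theta(1)$ for terms that vanish as $\theta\to0$, uniformly in $p$ and $u$. We show by induction that $\E\|U_k-u_k^*\|^2=o_\theta(1)$.

Assume this for all indices below $k$. Let $U'$ agree with $U$ at those indices, and for $i\ge k$ let $U_i'$ be $u_i^*$ rounded to the grid. The $u_i^*$ have bounded norm, so the rounding error is at most $\theta$ for small $\theta$. Then $J_i(U')=J_i(U)$ for $i<k$, and $J_i(U')=J_i(u^*)+o_\theta(1)=O(1)$ for $i\ge k$. Comparing $U$ with $U'$ and dividing by $\theta^k$ gives
\[
J_k(U)\le J_k(u^*)+o_\theta(1).
\]
In particular $J_k(U)=O(1)$. By the induction hypothesis, replacing $F_k(U_{<k})$ by $a_k$ changes $J_k(U)$ by $o_\theta(1)$. After this replacement it equals
\[
\ell(u_k)+\lambda\|u_k-a_k\|^2+\lambda\E\|U_k-u_k\|^2\ \ge\ J_k(u^*)+\lambda\E\|U_k-u_k^*\|^2,
\]
by strong convexity. This completes the induction. Hence $\|u_T-u_T^*\|=o_\theta(1)$, and for small $\theta$ we have w.h.p.\ $\|u_T-\beta_0\|^2\le\Ramp+\eps_0$ for all such $u$.

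Finally, let $\cK_p$ be the set of triples $(\sum_k\theta^kM_k,\,c,\,u_T)$ with
\[
M_k\succeq\lift(u_k),\qquad\Tr M_k\le C,\qquad\rho(u)\le c\le C .
\]
It is bounded and of polynomial size. For $C$ large it contains the point corresponding to a minimizer of \eqref{eq:copies}. Since $\Gamma\succeq0$, every $\eps$-minimizer of $\cK_p$ comes from an $\eps$-minimizer of \eqref{eq:copies}.\hfill$\square$

\section{Proof of Theorem \ref{thm:gap}}\label{app:gap}

We find a fractional point of the cube that fits the data, round it at random, and hide the rounding error as a subcritical spike. At $\delta=\delta_\amp$ the fixed point of Bayes-AMP is such a point, with no room to spare. The first step shows that it can be improved.

\medskip\noindent\textbf{Step 1: A scalar problem.}
Let $\beta$ be uniform on $\{\pm1\}$ and let $g\sim\normal(0,1)$ be independent of it. For a function $\varphi(\beta,g)\in(-1,1)$, smooth in $g$ with bounded derivative, put $f=\varphi-\beta$, $\omega=1-\varphi^2$ and
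\[
\delta_1(\varphi)=\frac{(\E gf)^2}{\E f^2},\qquad\delta_2(\varphi)=\frac{(\E\omega)^2}{\E\omega^2},\qquad\kappa(\varphi)=\E(\partial_gf)^2-\E f^2 .
\]
We claim that some $\varphi$ satisfies
\begin{equation}\label{eq:scalar}
\delta_\amp<\delta_1(\varphi)<\delta_2(\varphi),\qquad\kappa(\varphi)<0,\qquad\E gf>0 .
\end{equation}

The ratio $\mmse(\tau^2)/\tau^2$ tends to zero at $0$ and at $\infty$, so it has a maximizer $\tau$. Let $s=\beta+\tau g$, and let $\varphi_0=\tanh(s/\tau^2)$ be the posterior mean. At $\varphi_0$ we have $\E f^2=\E\omega=\mmse(\tau^2)=:\mathsf m$ and $\partial_gf=\omega/\tau$, so that $\E gf=\mathsf m/\tau$. Stationarity of the ratio and \eqref{eq:derivative} give $\E\omega^2=\mathsf m\tau^2$. Therefore
\[
\delta_1(\varphi_0)=\delta_2(\varphi_0)=\delta_\amp,\qquad\kappa(\varphi_0)=0 .
\]
The $L^2$ gradients of the three functionals at $\varphi_0$ are
\begin{gather*}
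\nabla\delta_1=\frac2{\tau^2}(s-\varphi_0),\qquad\nabla\delta_2=-\frac4{\tau^2}\,\varphi_0\Big(1-\frac\omega{\tau^2}\Big),\\
\nabla\kappa=2(-\partial_g^2f+g\partial_gf-f)=2\Big(\frac{(2\varphi_0+s)\omega}{\tau^2}-\varphi_0\Big)+2\beta\Big(1-\frac\omega{\tau^2}\Big).
\end{gather*}
View these as functions of $(\beta,s)\in\{\pm1\}\times\R$. Only the third depends on $\beta$. The first is unbounded, and the second is bounded and nonzero. So they are linearly independent, and there is a smooth compactly supported $\psi$ along which $(\delta_1,\delta_2,\kappa)$ has derivative $(1,2,-1)$. For small $\eta>0$, the function $\varphi=\varphi_0+\eta\psi$ satisfies \eqref{eq:scalar}.

Fix this $\varphi$. Set $\delta_+=\delta_1(\varphi)$ and $c_0=(1-\E\beta\varphi)/2>0$. We may intersect $\cC_p$ with $\{M\succeq0,\ \Tr M=2,\ M_{p+1,p+1}=1\}$. We may then assume $\delta=\delta_+$, because appending rows to $X$ can only increase $n\<\Gamma,M\>$. In particular $\E gf=(\delta\,\E f^2)^{1/2}$.

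\medskip\noindent\textbf{Step 2: A fractional point that fits the data.}
Let $g_0,g_1,\dots$ be independent standard Gaussian scalars, independent of $\beta$. Define $\bar g_0=g_0$ and
\[
\mu_k=f(\beta,\bar g_k),\qquad\bar g_{k+1}=(\E f^2)^{-1/2}\sum_{i=1}^{k+1}\E[q_i\mu_k]\,g_i ,
\]
where $q_1,q_2,\dots$ is the Gram--Schmidt orthonormalization of $\mu_0,\mu_1,\dots$ in $L^2$. Each $\bar g_k$ is standard Gaussian and independent of $\beta$. For $i,k\ge1$,
\begin{equation}\label{eq:cancel}
\E[g_i\mu_k]=\E[g_i\bar g_k]\,\E[gf]=\sqrt\delta\,\E[q_i\mu_{k-1}].
\end{equation}
Inductively $\E[g_k\mu_k]>0$, while $\mu_0,\dots,\mu_{k-1}$ are independent of $g_k$. So the orthonormalization never degenerates.

Let $e_k=\E(\mu_k-\mu_{k-1})^2$. For $k\ge1$ we have $\E(\bar g_{k+1}-\bar g_k)^2=e_k/\E f^2$. Expand $f$ in Hermite polynomials of $g$, and use $1-x^j\le j(1-x)$ for $|x|\le1$. This gives
\[
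e_{k+1}\le\E(\partial_gf)^2\cdot\E(\bar g_{k+1}-\bar g_k)^2=\frac{\E(\partial_gf)^2}{\E f^2}\,e_k .
\]
Since $\kappa(\varphi)<0$, it follows that $e_k\to0$.

Now take $p$ independent copies of these scalars. Let $\beta_0$ and $\boldsymbol\mu_k$ be the vectors of copies of $\beta/\sqrt p$ and $\mu_k/\sqrt p$, and let $\boldsymbol g_k$ be the vector of copies of $g_k$. Let $\boldsymbol q_1,\boldsymbol q_2,\dots$ be the Gram--Schmidt orthonormalization of $\boldsymbol\mu_0,\boldsymbol\mu_1,\dots$, continued arbitrarily in the unlikely event that it degenerates. Let $P_k$ project orthogonally to $\boldsymbol q_1,\dots,\boldsymbol q_k$. The vector $\boldsymbol q_k$ depends only on $\beta_0,\boldsymbol g_0,\dots,\boldsymbol g_{k-1}$. So $T$ applications of \eqref{eq:bartlett} construct $X^\sT X\sim\mathsf W(n,I)$, independent of $\beta_0$, as
\[
\frac{X^\sT X}n=H+\frac{PG^\sT GP}n,\qquad H=\frac1n\sum_{k=1}^Tu_ku_k^\sT,\qquad u_k=\chi_k\boldsymbol q_k-P_k\boldsymbol g_k,\qquad P=P_T .
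\]
Here $G$ is standard Gaussian and independent of $\cF=\sigma(\beta_0,\boldsymbol g_0,\dots,\boldsymbol g_T,\chi_1,\dots,\chi_T)$.

Put $\boldsymbol\mu=\boldsymbol\mu_{T-1}$, so that $P\boldsymbol\mu=0$. We have $\|(I-P_k)\boldsymbol g_k\|=O_P(1)$. By the law of large numbers and \eqref{eq:cancel},
\[
\frac{\<u_k,\boldsymbol\mu\>}{\sqrt n}\to\E\big[q_k(\mu_{T-1}-\mu_{T-2})\big],\qquad\text{and hence}\qquad\boldsymbol\mu^\sT H\boldsymbol\mu\to e_{T-1}.
\]

\medskip\noindent\textbf{Step 3: Rounding.}
Given $\cF$, and independently of $G$, draw $\beta'\in\{\pm p^{-1/2}\}^p$ with independent coordinates and mean $\beta_0+\boldsymbol\mu$. This is possible because $|\varphi|<1$. Put
\[
\xi=\beta'-\beta_0-\boldsymbol\mu,\qquad v=(1-\theta)\,\xi/\sqrt{\E\omega}.
\]
Then $\sum_j\E[v_j^2\mid\cF]\to(1-\theta)^2$ and $\delta p\sum_j\E[v_j^2\mid\cF]^2\to(1-\theta)^4\delta/\delta_2(\varphi)$. By \eqref{eq:scalar}, the law of $v$ given $\cF$ is w.h.p.\ subcritical.

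Let $J=[I,\beta_0]$. Since $y=X\beta_0$, we have $\<\Gamma,M\>=\<X^\sT X/n,JMJ^\sT\>$. Define
\[
V(G)=\min\big\{\<H+PG^\sT GP/n,\ JMJ^\sT\>:\ M\in\cC_p,\ \<b(M),\beta_0\>\le1-c_0\big\}.
\]
The feasible set contains $\lift(-\beta_0)$. Given $\cF$, this is a function of the form considered in Proposition \ref{prop:blind}. Since $\<\beta',\beta_0\>\to1-2c_0$, the matrix $M=\lift(\beta')$ is w.h.p.\ feasible, and for it $JMJ^\sT=(\boldsymbol\mu+\xi)(\boldsymbol\mu+\xi)^\sT$. The vector $\xi$ is asymptotically orthogonal to every $\cF$-measurable vector of bounded norm, and it is parallel to $v$. Therefore
\[
V(G_v)\le\boldsymbol\mu^\sT H\boldsymbol\mu+\frac{\|G_v\xi\|^2}n+o_P(1)=e_{T-1}+(1-\|v\|^2)\|\xi\|^2+o_P(1)\le e_{T-1}+2\theta+o_P(1).
\]
Choose $T$ and $\theta$ so that $e_{T-1}+2\theta<\eps/2$. By Proposition \ref{prop:blind}, w.h.p.\ $V(G)\le\eps$. A minimizer $M$ has $\<\Gamma,M\>\le\eps$ and $\|b(M)-\beta_0\|\ge\<\beta_0-b(M),\beta_0\>\ge c_0$.\hfill$\square$

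\end{document}
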